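# Incommensurate phases of the 3D ANNNI model at arbitrarily low temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** An exact recursion for the effective fields acting between the layers of the three-dimensional ANNNI model is derived and controlled by a convergent expansion. It is used to prove that, for any ferromagnetic couplings $J_0,J_1$ and at every sufficiently low temperature, the phase diagram contains a devil's staircase. As $J_2$ is varied, the wave number (in units of $\pi$) runs continuously through an interval and locks at each interior rational value. Every irrational value is realized by incommensurate Gibbs states. For $J_1>4J_0$ the staircase starts at the phase $\langle3\rangle$.

## I. Introduction

This paper deals with the axial next-nearest-neighbour Ising (ANNNI) model on the simple cubic lattice, which goes back to Elliott [1] and is reviewed in [2]. At zero temperature its ferromagnetic and $\langle2\rangle$ phases meet at an infinitely degenerate point. We ask which modulated structures occur just above this point.

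Most of what is known comes from formal expansions and numerical approximations. Fisher and Selke [3] found the sequence of commensurate phases $\langle2^m3\rangle$. Fisher and Szpilka [4] concluded that it terminates at any fixed temperature, and that mixed phases $\langle2^m32^{m+1}3\rangle$ appear for a range of large $m$. Higher temperatures have been studied by mean-field theory [5], tensor-product states and Monte Carlo simulation [6]. Šurda [7] iterated 256 approximate effective fields from layer to layer. For $J_1=J_0$ he found only commensurate phases at low temperature, and incommensurate structures at high temperature.

The rigorous work of Dinaburg, Mazel and Sinai [8] concerns commensurate phases. To our knowledge, no incommensurate state of the model has been established at any temperature. Thermally stable non-periodic order has been proved for specially designed models, with interactions of infinite range in three dimensions [9] and of finite range in four [10].

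Here we prove that the ANNNI model itself has incommensurate Gibbs states, and infinitely many commensurate phases, at each sufficiently low temperature. This includes the case $J_1=J_0$ of [7].

Our reduction to an effective one-dimensional energy follows the idea of Holický and Zahradník [11]. We give a full construction because we need more than exponential decay of this energy: we need the sign of its interactions at all distances. The sign comes from a renewal equation of Ornstein–Zernike type [12], which is an exact counterpart of the transfer matrix of [4] and of the iteration of [7]. The last step adapts Aubry's crossing argument [13].

Section II defines the model, constructs the effective energy and determines the sign of its interactions. Section III states and proves the theorem on the phase diagram.

## II. Model and method

### A. Walls and loops

The spins $\sigma_{r,k}=\pm1$ are labelled by a column $r\in\mathbb Z^2$ and a layer $k\in\mathbb Z$. With $J_0,J_1,J_2>0$,

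$$\mathcal H=-J_0\sum_{\langle r,r'\rangle,k}\sigma_{r,k}\sigma_{r',k}-J_1\sum_{r,k}\sigma_{r,k}\sigma_{r,k+1}+J_2\sum_{r,k}\sigma_{r,k}\sigma_{r,k+2}.\tag{1}$$

Put $w=e^{-2J_0/T}$, $z=w^4$, $x=e^{-4J_2/T}$ and $\mu=(4J_2-2J_1)/T$.

A spin sequence $s=(s_k)$ has a *wall* where $\tau_k=(1-s_ks_{k+1})/2$ equals 1. An *$l$-band* consists of $l$ equal spins between two walls. Up to a constant, the Boltzmann factor of a column is

$$\prod_k e^{\mu\tau_k}\,x^{\tau_{k-1}\tau_k}.\tag{2}$$

We identify $s$ with the configuration all of whose columns equal $s$. Flipping the spins in a set $F$ gives $s^F$.

Fix $J_0$ and $J_1$, and set $\lambda=J_1/J_0$ and $\bar\lambda=\min(\lambda,4)$. Fix also $0<\kappa<\bar\lambda/4$, and let

$$m_-=\lfloor w^{\lambda/2-2-\kappa}\rfloor,\qquad m_+=\lfloor w^{\kappa-2}\rfloor.\tag{3}$$

Throughout, $T$ is small and $0\le\mu\le8z$, so that $x\le w^\lambda$. Constants $C$, and quantities $o(1)$ as $T\to0$, are uniform in everything except $J_0,J_1,\kappa$.

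A bond within a layer is *broken* if its spins differ. The connected components of the edges dual to broken bonds are called *loops*. A loop $\gamma$ has length $|\gamma|\in\{4,6,\dots\}$. Its inside $\mathrm{In}(\gamma)$ is the set of at most $|\gamma|^2$ sites whose flipping creates it. The loop is *long* if $|\gamma|>1000$, and *short* otherwise. Its *halo* consists of the layers within distance $h(\gamma)=3+\lceil2\ln|\gamma|\rceil$ of it.

For a family $\Gamma$ of disjoint loops, $|\Gamma|$ is the total length and $\mathrm{In}(\Gamma)$ is the union of the insides. Flipping the insides in turn takes $\sigma$ to $\sigma^\Gamma$.

We work in $\Lambda=Q\times[-H,H]$ with boundary condition $s$. Here $Q$ is a square, or a torus much larger than all length scales in use. Only loops whose inside lies in $\Lambda$ and whose halo lies in $[-H,H]$ are *allowed*. The weight $W(\Gamma)$ is $w^{|\Gamma|}$ times the ratio of the factors (2) for $s^\Gamma$ and for $s$.

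### B. Cuts

Suppose that $s$ contains consecutive blocks $B_0,\dots,B_{d+1}$, $d\ge0$, of constant spin and alternating sign. The blocks $B_1,\dots,B_d$ are 2-bands or 3-bands. The two end blocks have two layers each and may belong to longer bands. The wall between $B_c$ and $B_{c+1}$ is called the *cut* $c$.

Let this cut lie between layers $k$ and $k+1$. In a given column put $a=0,1,2,3$ according as neither of the layers $k,k-1$, only $k$, only $k-1$, or both differ from $s$. Define $b$ likewise from the layers $k+1,k+2$.

Let $\mathsf T(a,b)$ be the product of the three factors of (2) that contain $\tau_k$, normalized by $\mathsf T(0,0)=1$. For $\mu=0$, counting 1-bands gives

$$\mathsf T=\begin{pmatrix}1&1&x&1\\1&x^2&1&x\\x&1&x^2&1\\1&x&1&1\end{pmatrix}.$$

The difference $f(a,b)=\mathsf T(a,b)-\mathsf T(a,0)\mathsf T(0,b)$ vanishes if $a=0$ or $b=0$. As a $3\times3$ matrix,

$$f=-(1-x)\,E\,[M+xe_{11}+O(z)]\,E,\qquad M=\begin{pmatrix}1&1&1\\1&0&1\\1&1&0\end{pmatrix},\tag{4}$$

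where $E=\mathrm{diag}(1,-1,1)$ and the $e_{ab}$ are matrix units. Moreover $f(2,2)=0$ for every $\mu$.

For each cut introduce commuting variables $t_c,u_{c,a},v_{c,b}$ with $a,b=1,2,3$, and put $u_{c,0}=v_{c,0}=0$. We impose $t_c^3=t_c^2$. Every product of two variables of the same cut, other than $t_c^2$, is declared zero.

The weight $W$ is now modified in two ways. In each column, $\mathsf T(a,b)$ is replaced by

$$[\mathsf T(a,0)+u_{c,a}]\,[\mathsf T(0,b)+v_{c,b}]+t_cf(a,b).\tag{5}$$

In addition, each long loop receives a factor $t_c^2$ for every cut inside its halo. The product of these factors over a family $D$ is an idempotent $\pi_D$.

The *physical values* $t=1$, $u=v=0$ restore the original model. Multiplication by $t_c^2$ gives the variables of cut $c$ their physical values.

The *plain norm* of a polynomial is the sum of the moduli of its coefficients. In the *weighted norm*, a monomial has weight $w^{-(1-\eta)\sum_Bg_B}$, where $\eta=\kappa/20$ and $g_B$ is defined as follows. We say that $t_c$ touches $B_c$ and $B_{c+1}$, that $u_{c,a}$ touches only $B_c$, and that $v_{c,b}$ touches only $B_{c+1}$. Then $g_B$ is 0 if $B$ is untouched, 6 if it is touched by a square $t_c^2$, and 4 otherwise. For a 3-band touched on both sides we add $\bar\lambda$.

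Since $\bar\lambda\le4$, the exponent $g_B$ is subadditive under multiplication. Both norms are therefore submultiplicative.

Call a pair $(r,c)$ *active* if the configuration produced by the long loops alone agrees with $s$ on $B_c\cup B_{c+1}$ in column $r$. At an inactive pair some long loop supplies $t_c^2$, so we may use $\mathsf T(a,b)$ there instead of (5). With this convention,

$$W(\Gamma\cup D)=W(\Gamma)\,\omega(D|s^\Gamma)$$

whenever no short loop of $\Gamma$ encloses a site within distance 5 of $\mathrm{In}(D)$. Here $\omega(D|\sigma)$ is $w^{|D|}\pi_D$ times the ratio of the factors for $\sigma^D$ and for $\sigma$. The numerator uses (5) at those pairs where $\sigma$, with the long loops of $D$ flipped, agrees with $s$ on $B_c\cup B_{c+1}$.

Let $U_0(s)=\sum_k(-\mu\tau_k+\tau_{k-1}\tau_k)$. Only differences of such formal sums will be used.

**Lemma 1.** *If $\sigma$ has no 1-band within vertical distance 5 of $\mathrm{In}(D)$, then*

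$$\|\omega(D|\sigma)\|\le\varepsilon^{|D|}\exp\Big(-\sum_r[U_0(\sigma^D_r)-U_0(\sigma_r)]\Big),\tag{6}$$

*with $\varepsilon=Cw$ in the plain norm and $\varepsilon=Cw^\eta$ in the weighted norm.*

*Proof.* Flipping $D$ can create 1-bands but cannot destroy any, and $x\le e^{-1}$. At active pairs, nonzero $a$ or $b$ is due to short loops, so there are at most $C|D|$ such pairs. Expanding (5) at these pairs costs $C^{|D|}$. This settles the plain norm.

In the weighted norm, the halo of a long loop costs at most $w^{-10(h(\gamma)+1)}\le w^{-|\gamma|/2}$. Now take a monomial arising from (5), and let $\ell$ be the total length of the short loops in a block $B$. If $B$ is touched, then $\ell\ge4$. A square $t_c^2$ needs flips in two columns, and then $\ell\ge6$. So $g_B\le\ell$, except possibly for a 3-band touched on both sides.

Consider such a band. If one of the touching columns has a 1-band in the central layer, its factor $x\le w^{\bar\lambda}$, which is not part of (5), pays for the extra $\bar\lambda$. Otherwise at least two layers contain loops, so $\ell\ge8\ge4+\bar\lambda$.

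If in the latter case the band is touched by a square, then $\ell\ge10\ge6+\bar\lambda$. Indeed, $\ell=8$ would mean two single flips in the outer layer on the side of the square, leaving the other side untouched.

In all cases a factor $w^{\eta\ell}$ is left over. ∎

### C. The effective energy

Choose a large integer $h_1$, independent of $T$, and put

$$h_{n+1}=h_n^4,\qquad L_n=h_n^{16},\qquad\delta_n=L_n^{-3},\qquad a_n=1+2^{-n}.$$

For a finite connected set $X$ of sites, $\mathrm{ht}\,X$ is the number of its layers and $\bar X$ is the set of its columns. The product of $\bar X$ with these layers is denoted by $X^*$.

A *potential* is a family $\varphi(X,\sigma)$ depending on $\sigma$ only through its restriction to $X$. Its norms are

$$\|\varphi\|_n=\sup_{\mathbf i}\sum_{X\ni\mathbf i}e^{a_n\mathrm{ht}X+\delta_n|X|}\sup_\sigma\|\varphi(X,\sigma)\|.\tag{7}$$

**Proposition 2.** *There are potentials $\Phi_n=\varphi_*+\varphi_1+\dots+\varphi_n$ such that, in either norm,*

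$$\|\varphi_*\|_1\le C\varepsilon^4,\qquad\|\varphi_n\|_n\le\varepsilon^5e^{-\sqrt{h_n}},\tag{8}$$

*and the following statements hold.*

*(a) $\Phi_n(X,\cdot)$ involves only cuts within the vertical range of $X$. For $X\subset\Lambda$ not winding around the torus, its physical value $\Phi_n^0$ is independent of $\Lambda$ and of the cuts. This value is invariant under translations and spin reversal, and continuous in $\mu$. On sequences without 1-bands, the terms of $\varphi_*$ are the weights $\omega$ of single loops of length 4.*

*(b) Define*

$$U_n(s)=U_0(s)-\sum_{X:\,0\in\bar X}\Phi_n^0(X,s)/|\bar X|,\qquad U=\lim_nU_n.\tag{9}$$

*Call $s$ $n$-stable if $U(s^F)-U(s)\ge-|F|/(2L_n)$ for all finite $F$. For such $s$, the sum of $W(\Gamma)$ over all families of allowed loops of length at most $L_n$ is*

$$Z_n(s)=\exp\sum_X\Phi_n(X,s).\tag{10}$$

*In the corresponding physical probability measure, each spin differs from $s$ with probability at most $Cz$.*

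*Proof.* We use induction on $n$, starting from $\Phi_0=0$. The potentials for $\Lambda=\mathbb Z^3$ without cuts, which define $\Phi^0$, are constructed along with the others.

Let $U^{[j]}$ be $U_{j-1}$ with the terms of height greater than $h_j$ omitted. The bounds (8) have two consequences.

First, for $j\le n$, flipping a set $F$ changes $U^{[j]}$ and $U_{n-1}$ by amounts that differ by at most $|F|/(4L_j)$. Once the induction is complete, the same holds for $U$. We call this the *comparison bound*.

Second, for every site $\mathbf i$,

$$\sum_{X:\,\mathbf i\in X^*}\big(e^{\mathrm{ht}X}+L_n^2\,1_{|X|>L_n}\big)\sup_\sigma\|\Phi_{n-1}(X,\sigma)\|\le1.\tag{11}$$

Indeed, $\mathbf i$ is within distance $|X|$ of $X$, so $\varphi_j$ contributes at most $C\delta_j^{-3}\|\varphi_j\|_j$.

*Step 1: removal of components.* Let $V_n^a(D)$ be the set of sites within horizontal sup-distance $aL_n$ and vertical distance $ah_n$ of some loop of $D$. Two loops $\gamma,\gamma'$ are *$n$-linked* if $\gamma'$ meets $V_n^{10}(\gamma)$. This relation splits a family into *$n$-components*.

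The instability of the background $\sigma$ near $D$ is measured by

$$\xi_n(D|\sigma)=L_n\max\frac{U^{[n]}(\sigma_r)-U^{[n]}(\sigma_r^F)}{|F|},$$

where the maximum is over $\emptyset\ne\{r\}\times F\subset V_n^1(D)$. Put $\chi_n(D|\sigma)=0$ if $D$ has a loop longer than $L_n$, and $\chi_n=\min\{1,(2-\xi_n)_+\}$ otherwise. This number depends only on $\sigma$ in $V_n^2(D)$. Set

$$\varrho_n(\Gamma|\sigma)=\prod_{j\le n}\ \prod_{j\text{-components }D\text{ of }\Gamma}\big[1-\chi_j(D|\sigma^{\Gamma\setminus D})\big].$$

For $N\ge n$ we shall establish

$$Z_N(s)=\sum_\Gamma W(\Gamma)\,\varrho_n(\Gamma|s)\exp\sum_X\Phi_n(X,s^\Gamma),\tag{12}$$

where $\Gamma$ runs over the families defining $Z_N$.

In (12) for $n-1$, insert $1=\chi_n+(1-\chi_n)$ for each $n$-component. Call the components that receive $\chi_n$ *removed*. Fix the remaining family $\Gamma$ and write $\sigma=s^\Gamma$. The inside of a removed component avoids the neighbourhoods $V_n^2$ of all other components. Hence $W$, $\chi_n$ and $\varrho_{n-1}$ factorize.

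Call $X$ *small* if $|X|\le L_n$ and $\mathrm{ht}X\le h_n$, and *large* otherwise. A small set meets the inside of at most one removed component. So each removed component $D$ carries the activity

$$\zeta(D|\sigma)=(\chi_n\varrho_{n-1}\omega)(D|\sigma)\,\exp\sum_{X\text{ small}}[\Phi_{n-1}(X,\sigma^D)-\Phi_{n-1}(X,\sigma)].\tag{13}$$

We set $\zeta=0$ if a broken bond of $\sigma$ meets $V_n^{10}(D)$. Removed components interact only through the large sets and through the condition of being unlinked.

*Step 2: energy of a removed component.* Suppose $\zeta(D|\sigma)\ne0$. Flipping a 1-band lowers $U^{[n]}$ by at least $1/2$. Therefore $\xi_n<2$ excludes 1-bands from $V_n^1(D)$, and Lemma 1 applies. We claim that

$$\|\zeta(D|\sigma)\|\le(C\varepsilon)^{|D|}e^{-\mathcal E(D)},\qquad\mathcal E(D)=\sum_r[U_{n-1}(\sigma_r^D)-U_{n-1}(\sigma_r)].\tag{14}$$

A set $X$ contributes to (13) or to $\mathcal E(D)$ only if $X^*$ meets $\mathrm{In}(\gamma)$ for some $\gamma\in D$. Suppose that $\gamma$ is long, that no loop of $D$ crosses $X^*$, that $|X|\le L_n$, and that $\mathrm{ht}X\le h(\gamma)$.

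Such a set is small and lies in $\Lambda$ and in the halo of $\gamma$. The factor $\pi_D$ in $\omega$ therefore turns $\Phi_{n-1}(X,\cdot)$ into $\Phi^0_{n-1}(X,\cdot)$. Both $\sigma$ and $\sigma^D$ are horizontally constant on $X^*$. Hence $X$ contributes equally to the exponent of (13) and to $-\mathcal E(D)$.

The other sets are bounded by (11). Those for which $X^*$ is crossed by $D$, or meets the inside of a short loop, contribute at most $C|D|$. Those with $\mathrm{ht}X>h(\gamma)$ or $|X|>L_n$ contribute at most $C\sum_\gamma|\gamma|^2(e^{-h(\gamma)}+L_n^{-2})\le C|D|$. This proves (14).

*Step 3: pieces not removed earlier cost energy.* Let $N_j$ be the number of $j$-components of $D$, and $N_0$ the number of its loops. We show that

$$\mathcal E(D)+4|D|\ge0,\qquad\mathcal E(D)+4|D|\ge L_jN_j\quad(1\le j<n).\tag{15}$$

At most $|D|/L_j$ of the $j$-components have total length greater than $L_j$. Let $D'$ be one of the others. Since $\varrho_{n-1}\ne0$, we have $\xi_j(D'|\sigma^{D\setminus D'})>1$. So in some column $r'$ of this background, flipping a set $F'$ lowers $U^{[j]}$ by more than $|F'|/L_j$.

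No loop of that background enters $V_j^2(D')$, and $\mathrm{In}(D')$ meets at most $L_j^2$ columns. The same flip therefore gives the same gain in at least $3L_j^2$ columns of $\sigma^D$ within distance $L_j$ of $r'$.

Let $F_r$ be the union of the sets assigned in this way to column $r$. Sets coming from different $D'$ are more than $h_j$ apart, since the components are not $j$-linked. Their gains therefore add. By the comparison bound, flipping $F_r$ lowers $U_{n-1}(\sigma_r^D)$ by at least $3|F_r|/(4L_j)$.

The resulting column differs from $\sigma_r$ only within $V_n^1(D)$. Since $\xi_n<2$, its energy lies below that of $\sigma_r$ by at most $3/L_n$ per differing spin. Using $|\mathrm{In}(D)|\le L_n|D|$, we obtain

$$\mathcal E(D)\ge\sum_r\frac{|F_r|}{2L_j}-3|D|\ge L_j\Big(N_j-\frac{|D|}{L_j}\Big)-3|D|.$$

Taking all $F_r$ empty gives the first inequality of (15).

*Step 4: summation.* Average (15) with weights $2^{-j}$. Since $2^{-j}L_j\ge100h_{j+1}$ and $h_1N_0\le C|D|$,

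$$\|\zeta(D|\sigma)\|\le(C\varepsilon)^{|D|}e^{-100\Sigma},\qquad\Sigma=\sum_{j=1}^nh_jN_{j-1}\ge h_n.$$

The loops of $D$ have a spanning tree made of at most $N_{j-1}$ $j$-links for each $j$. Hence the *support* $V=V_n^{11}(D)$ has height at most $33\Sigma$. It also satisfies $\delta_n|V|\le|D|$.

At most $|\gamma|e^{h_j}C^\ell$ loops of length $\ell$ are $j$-linked to a given loop $\gamma$. Summing the trees leaf by leaf gives

$$\sum_{D:\,\mathbf i\in V}\sup_\sigma\|\zeta(D|\sigma)\|\,e^{a_n\mathrm{ht}V+3\delta_n|V|+|D|}\le C\varepsilon^4e^{-h_n}.\tag{16}$$

For $n\ge2$ we may replace $\varepsilon^4$ by $\varepsilon^6$. Indeed, a single loop of length 4 with no 1-band nearby has $\xi_1\le2\mu L_1<1$, and hence $\varrho_1=0$.

For each large $X$, write the exponential of the change of $\Phi_{n-1}(X,\cdot)$ as 1 plus a remainder. The remainder has norm at most $4\sup_\sigma\|\Phi_{n-1}(X,\sigma)\|$. The sets occurring in $\varphi_*$ are not large. By (8), the remainders with $X\ni\mathbf i$, weighted by $e^{a_n\mathrm{ht}X+3\delta_n|X|}$, therefore sum to at most

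$$C\varepsilon^5\big(e^{-2^{-n}h_n}+e^{-L_{n-1}/2}\big).$$

Group the removed components and the remainders into polymers by intersection of their supports. Weights factorize over disjoint polymers.

We now use the standard tree and cluster estimates [14] in the following form. Suppose that the majorants of the objects containing any given site, weighted by $e^{a\,\mathrm{ht}X+3\delta|X|}$, sum to at most $\beta\le\delta$. Then the polymers obey the same bound with $2\delta$ in place of $3\delta$. The cluster expansion of the logarithm converges and obeys it with $\delta$. These are statements about absolutely convergent series, so they hold in any commutative Banach algebra.

Define $\varphi_n(X,\sigma)$ as the sum of the clusters with total support $X$. For $n=1$, first separate off the clusters consisting of one loop of length 4, which form $\varphi_*$. The others have total length at least 6 and sum to $O(\varepsilon^6)$.

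This proves (8) and (12). Part (a) follows from the locality of the activities, the continuity of $\chi_n$, and the uniform convergence of the series.

*Step 5: stable sequences.* Take $N=n$ in (12). Each $n$-component $D$ then has background $s$ on $V_n^2(D)$. If $s$ is $n$-stable, the comparison bound gives $\xi_n\le3/4$. So only $\Gamma=\emptyset$ survives, which proves (10).

With physical weights, the construction deletes each $j$-component at stage $j$ with probability $\chi_j$, until nothing is left. By (11), adding $D$ to the components deleted at a given stage multiplies the weight by at most $\zeta e^{|D|}$. The probability that $D$ is deleted at that stage is thus at most $\sup_\sigma\zeta(D|\sigma)\,e^{|D|}$.

A spin differing from $s$ lies inside some deleted loop. Summing (16) over the stages bounds its probability by $Cz$. ∎

### D. Effective fields and the sign of the interaction

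Consider four sequences $s^{ij}$, $i,j\in\{0,1\}$, without 1-bands, that agree on $B_0,\dots,B_{d+1}$. The part below these blocks depends only on $i$, and the part above only on $j$. For $i=1$ the block $B_0$ is a 2-band, while for $i=0$ it belongs to a longer band. The same applies to $j$ and $B_{d+1}$. Put

$$I=U(s^{00})+U(s^{11})-U(s^{01})-U(s^{10}).$$

Among $B_1,\dots,B_d$, the 3-bands divide the 2-bands into *runs*, possibly empty. The first and the last run are counted too.

**Proposition 3.** *Suppose that every run has $\nu-2$ or $\nu-1$ members, where $2\le\nu\le m_++3$, and that $\nu>m_-$ if a 3-band is present. Suppose also that each of the four sequences satisfies $U(s^F)-U(s)\ge-|I|$ for all finite $F$. Then $I>0$, for all $T$ below a threshold independent of the sequences.*

*Proof.* Let $p$ be the total number of layers in the blocks. By (8), $|I|\le Cze^{-p}$. Choose the largest $n$ with $L_n\le w^{-2}e^p$. All four sequences are then $n$-stable.

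Define $I_n$ like $I$, using $U_n$. Since $\sqrt{h_{n+1}}>(w^{-2}e^p)^{1/32}$, the bounds (8) give $|I-I_n|<z^p$. It suffices to prove that $I_n\ge z^p$.

*Step 1: exact recursion.* Let $Q$ be a torus, and let $\Psi=|Q|^{-1}\ln Z_n$ be given by (10). As $Q$ and $H$ grow, the physical value of $\Psi^{00}+\Psi^{11}-\Psi^{01}-\Psi^{10}$ tends to $-I_n$.

Work modulo $t_c^2$. No halo of a long loop then contains the cut $c$, and at most one column carries a variable of this cut. By (5) and horizontal translation invariance,

$$Z_n=Z^-Z^+\big[1+|Q|\,(u_c\cdot\Theta_c^-+v_c\cdot\Theta_c^++t_c\,\Theta_c^-f\,\Theta_c^+)\big].$$

Here $Z^-$ and the 3-vector $\Theta_c^-$ depend only on the spins and variables below the cut. Likewise $Z^+$ and $\Theta_c^+$ depend only on those above it. The vectors $\Theta_c^\pm$ are the effective fields of the two half-lattices.

Our algebra is a direct sum of copies of $\mathbb R$ extended by nilpotents. The factors $Z^\pm$ are positive when $u=v=0$ and each $t$ is 0 or 1. Logarithms are therefore unambiguous, and

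$$\Psi=\Psi^-+\Psi^++u_c\cdot\Theta_c^-+v_c\cdot\Theta_c^++t_c\,\Theta_c^-f\,\Theta_c^+\pmod{t_c^2},\tag{17}$$

where $\Psi^\pm=|Q|^{-1}\ln Z^\pm$. We introduce the following quantities.

- $G_c$ is the physical value of $\Theta_c^-(s^{0j})-\Theta_c^-(s^{1j})$.
- $K_{c'c}(b,a)$ is the coefficient of $v_{c',b}\,t_{c'+1}^2\cdots t_{c-1}^2\,u_{c,a}$ in $\Psi$. By (17) it is the same for all four sequences.
- $P_c(a)$ is the coefficient of $t_0^2\cdots t_{c-1}^2u_{c,a}$ in $\Psi^{0j}-\Psi^{1j}$.
- $P'_c(b)$ is the coefficient of $v_{c,b}t_{c+1}^2\cdots t_d^2$ in $\Psi^{i0}-\Psi^{i1}$.
- $R$ is the coefficient of $t_0^2\cdots t_d^2$ in $\Psi^{00}+\Psi^{11}-\Psi^{01}-\Psi^{10}$.

A physical value is the sum of the coefficients of all monomials in the $t_c$. Classify these monomials by the last cut whose exponent is not 2. By (17), exponent 0 cancels in the differences and exponent 1 factorizes. Hence

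$$G_c=P_c+\sum_{c'<c}G_{c'}fK_{c'c},\qquad -I_n=\lim\Big(R+\sum_{c=0}^dG_cfP'_c\Big).\tag{18}$$

*Step 2: the kernels.* By (8) in the weighted norm, the coefficient in $\Psi$ of a nonconstant monomial is at most the reciprocal of its weight. So if $K_{c'c}$ spans $q\ge2$ blocks, of which $q_3$ are 3-bands,

$$|K_{c'c}(b,a)|\le w^{(1-\eta)(6q+\bar\lambda q_3)}.\tag{19}$$

Up to a factor 4, the same bound holds for $P_c$ with $c\ge1$, for $P'_c$ with $c<d$, and for $R$. The end blocks are then counted as 2-bands.

By (8) in the plain norm, $P_0$ is given by single flips, up to $O(w^5)$. For $i=0$, the flip $a=1$ has weight $z(1+o(1))$, while the flip $a=2$ creates a 1-band in the lower layer of $B_0$. For $i=1$ the roles are exchanged. Thus $P_0$, and likewise $P'_d$, equals $z[(1,-1,0)+o(1)]$.

By (17), the kernel across one band is determined by that band in isolation. This system has only short loops, so its ordinary polymer expansion converges. The terms of total length at least $\ell$ sum to $O(w^\ell)$ for each fixed $\ell$.

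In a 2-band, a single flip gives $(b,a)=(1,2)$ or $(2,1)$. Hence

$$K=-zE\,[e_{12}+e_{21}+O(w^2)]\,E.\tag{20}$$

The entries with $b\ne2$ and $a\ne2$ need loops in both layers, and are $O(z^2)$.

In a 3-band, every entry except $(2,2)$ needs loops in two layers. Flipping two adjacent spins of one column gives $z^2$ in the entries $(3,2)$ and $(2,3)$. Flipping both outer spins of one column has weight $xz^2$ instead of the product $z^2$, which leaves $-(1-x)z^2$ in the entry $(1,1)$ of the logarithm. Every other term of length at most 8 contains a central flip alone in its column, and so carries a factor $x$. Hence

$$K=-z^2E\,[e_{11}+e_{23}+e_{32}+o(1)+O(x/z)\,e_{22}]\,E.\tag{21}$$

*Step 3: normalization.* Let $\mathcal N_0=(1-x)z$. Let $\mathcal N_c/\mathcal N_{c-1}$ be $(1-x)z$ if $B_c$ is a 2-band, and $(1-x)z^2\nu$ if it is a 3-band. Define the row vectors $y_c=-G_cfE/\mathcal N_c$, and use the norm

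$$\|y\|=\max(|y^1|/\nu,\ |y^2|,\ |y^3|/\nu).$$

Then $y_0=(2,1,2)+o(1)$. For $c\ge1$, Eq. (18) becomes

$$y_c=y_{c-1}A_{|B_c|}+\sum_{q=1}^{c+1}y_{c-q}\Delta_{c,q},\tag{22}$$

where $y_{-1}$ is a fixed unit vector used to write the term $P_c$, and

$$yA_2=(y^1+y^2,\ y^2,\ y^1+y^2),$$

$$yA_3=\nu^{-1}(y^1+y^2+y^3,\ y^1+y^2,\ y^1+y^3).$$

We claim that for some $\beta=o(1)$,

$$\|\Delta_{c,q}\|\le\begin{cases}\beta^q/\nu&\text{if }B_{c-q+1},\dots,B_c\text{ include no 3-band},\\ \beta^q&\text{otherwise.}\end{cases}\tag{23}$$

In the operator norm, the entries $(1,2)$ and $(3,2)$ count with a factor $\nu$, and the entries $(2,1)$ and $(2,3)$ with a factor $1/\nu$. Note also that $\nu w^2\le4w^\kappa$.

For a single 2-band, the entries $(1,2)$ and $(3,2)$ of $\Delta$ are $O(z)$. This follows from $f(2,2)=0$ and the remark after (20). The term $xe_{11}$ of (4) affects only the entry $(2,1)$. So $\|\Delta\|\le C(\nu z+w^2+x/\nu)=o(1)/\nu$.

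For a single 3-band, $f(2,2)=0$ confines the last term of (21) to the entries $(2,1)$ and $(2,3)$. So $\|\Delta\|\le o(1)+Cx/(z\nu^2)$. Here $x/(z\nu^2)\le w^{2\kappa}$, because $\nu>m_-$.

For $q\ge2$, Eq. (19) bounds the entries of $\Delta$ by

$$C^qw^{-\kappa q/2}(w^2)^{q-q_3}(w^{\bar\lambda-2}/\nu)^{q_3}.$$

Each 2-band supplies $w^2\le4w^\kappa/\nu$. Each 3-band supplies at most $w^{\bar\lambda/2}\le w^\kappa$, since $\nu\ge w^{\bar\lambda/2-2}$ when one is present. Passing to the operator norm costs $C\nu$. This gives (23) if there is at least one 2-band. If there is none, some run is empty, so $\nu=2$ and (23) holds again.

*Step 4: positivity.* Call $y$ *good* if $y^1\ge\nu\|y\|/4>0$ and $y^2,y^3\ge0$. Divide $B_1,\dots,B_d$ into *stretches*: the first run, and each 3-band together with the run after it. A stretch has at most $\nu$ bands. Products of consecutive matrices $A$ within it have norm at most 4.

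First ignore the errors $\Delta$. A first run of $m\in\{\nu-2,\nu-1\}$ members takes $(2,1,2)$ to $(2+m,1,2+m)$, which is good.

Now let $y$ be good, and put $Y=(y^1+y^2)/\nu\ge\|y\|/4$. The vector $\tilde y=yA_3A_2^m$ has

$$\tilde y^1=(m+1)Y+y^3/\nu\ge\nu Y/2,\qquad\tilde y^2=Y.$$

If $m\ge1$, then $\tilde y^3=\tilde y^1$. If $m=0$, then $\nu=2$ and $\|y\|/4\le\tilde y^3\le\tilde y^1$. Consequently

$$\|\tilde y\|\ge\|y\|/4,\qquad\tilde y^1\ge\nu\|\tilde y\|/2,\qquad\tilde y^2,\ \tilde y^3/\nu\ge\|y\|/8.$$

So after a perturbation of norm $o(1)\|y\|$, the vector $\tilde y$ is still good and has norm at least $\|y\|/5$.

We include the errors by induction on $c$. Let $y$ be the vector at the start of the current stretch. The hypothesis is that the norm falls by at most a factor 5 over each completed stretch, and never exceeds 5 times its initial value within a stretch. It gives $\|y_{c-q}\|\le C5^q\|y\|$.

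For each $q$, at most $q$ steps of a stretch fall under the second case of (23). The total error in a stretch is therefore at most

$$C\|y\|\sum_{q\ge1}(q+1)(5\beta)^q=o(1)\|y\|.$$

This closes the induction and shows that $y_d$ is good.

The same bounds apply to $R$ and to the terms with $c<d$ in the second equation of (18). Uniformly in $Q$ and $H$,

$$-R-\sum_cG_cfP'_c=z\mathcal N_d\big(y_d^1+y_d^2+o(1)\,\nu\|y_d\|\big)\ge z\mathcal N_d\,5^{-d-2}.$$

Since $z\mathcal N_d\ge(1-x)^{d+1}z^{p-2-d}$, we conclude that $I_n\ge z^p$. ∎

## III. Results and discussion

The structure $\langle2^m3\rangle$, in which $m$ 2-bands alternate with one 3-band, has wall density $\alpha_m=(m+1)/(2m+3)$. Its wave number is $\pi\alpha_m$. Recall that $J_2=J_1/2+\mu T/4$.

**Theorem.** *Let $J_0,J_1>0$, and let $\kappa$ and $m_\pm$ be as in (3). There are $T_0>0$ and $C$ with the following property. For every $T<T_0$ there are an interval $[\mu_-,\mu_+]\subset[0,8z]$ and a continuous map $\alpha(\mu)$ of it onto $[\alpha_{m_-},\alpha_{m_+}]$ such that:*

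*(i) For every $\mu\in[\mu_-,\mu_+]$ and every real $\theta$, the model (1) has a Gibbs state, invariant under horizontal translations, in which*

$$\mathrm{Prob}\big(\sigma_{r,k}\ne(-1)^{\lfloor\alpha(\mu)k+\theta\rfloor}\big)\le Ce^{-8J_0/T}\qquad\text{for all }r,k.\tag{24}$$

*(ii) Every rational number in $(\alpha_{m_-},\alpha_{m_+})$ is the value of $\alpha(\mu)$ on an interval of positive length.*

*Proof.* *Step 1: ground states of $U$.* Assign each term of $U$ to its lowest layer. Then $U=\sum_k\Upsilon(S^k\tau)$, where $S$ is the shift. By (8), $\Upsilon$ is a Hölder function of $\tau_0,\tau_1,\dots$, and it depends continuously on $\mu$.

Let $\bar e$ be the minimum of the mean of $\Upsilon$ over shift-invariant measures. The Mañé–Conze–Guivarc'h lemma [15] states that

$$\Upsilon=\bar e+e+\mathcal V\circ S-\mathcal V$$

for some Hölder functions $\mathcal V$ and $e\ge0$. Let $\mathcal M$ be the set of two-sided sequences with $e(S^k\tau)=0$ for all $k$. The invariant measures on $\mathcal M$ are exactly the minimizing ones.

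Suppose $\tau'$ arises from $\tau\in\mathcal M$ by replacing a finite word with one that is longer by $\ell\in\mathbb Z$. Telescoping gives

$$U(\tau')-U(\tau)-\ell\bar e=\sum_ke(S^k\tau')\ge0.\tag{25}$$

In particular, the sequences in $\mathcal M$ have no 1-bands and are $n$-stable for every $n$.

On sequences without 1-bands, Proposition 2(a) shows that $U$ equals $-\mu$ per band, plus $-2z$ per band of length at least 3. The remaining terms that involve any given layer total $o(z)$. We use this in (25) three times.

- Comparison with $\langle3\rangle$ gives $\bar e\le-2z/3+o(z)$. Shortening a band longer than 3 would violate (25), so $\mathcal M$ contains only 2-bands and 3-bands.
- At $\mu=0$ we have $\bar e\ge-2z/3-o(z)$. Lengthening a 2-band would violate (25), so $\mathcal M$ is $\langle3\rangle$.
- At $\mu=8z$, comparison with $\langle2\rangle$ gives $\bar e\le-4z+o(z)$. Shortening a 3-band would violate (25), so $\mathcal M$ is $\langle2\rangle$.

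Let $\mathcal D(\mu)$ be the set of wall densities of minimizing measures. It is a nonempty interval and its graph is closed, so it has the intermediate value property. It equals $\{1/3\}$ at $\mu=0$ and $\{1/2\}$ at $\mu=8z$.

Let $\mu_+$ be the smallest $\mu$ with $\alpha_{m_+}\in\mathcal D(\mu)$. Let $\mu_-$ be the largest $\mu\le\mu_+$ with $\alpha_{m_-}\in\mathcal D(\mu)$. For every $\mu\in[\mu_-,\mu_+]$, the set $\mathcal D(\mu)$ then meets $[\alpha_{m_-},\alpha_{m_+}]$.

*Step 2: the walls are evenly spread.* We claim that for these $\mu$ the set $\mathcal M$ is *balanced*. This means that the numbers of walls in any two of its words of equal length differ by at most one.

Otherwise take a shortest pair of words violating this. By minimality, the difference between their partial wall counts is exactly 1 at every intermediate position. So the words are $0\mathsf A0$ and $1\mathsf A1$, with a common middle $\mathsf A$.

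Since $11$ and $000$ do not occur, $\mathsf A$ begins with $01$ and ends with $10$. Sequences of $\mathcal M$ containing the two words can therefore serve as $s^{00}$ and $s^{11}$ in Section II D. Exchanging their upper parts gives $s^{01}$ and $s^{10}$.

We check the condition on runs. A run of exactly $m$ 2-bands between two 3-bands gives the word $00(10)^m100$, with $m+1$ walls. A run of at least $m+2$ contains $(10)^{m+2}1$, with $m+3$ walls. Both words have length $2m+5$. They cannot both occur in $\mathcal M$ if they are shorter than $0\mathsf A0$.

Let $m$ be the length of the shortest run in $0\mathsf A0$. By the preceding remark, all runs in $\mathcal M$ have at least $m-1$ members. Comparing densities gives $m-1\le m_+$.

If $B_1,\dots,B_d$ include a 3-band, then $0\mathsf A0$ is longer than $2m+5$. All runs in $\mathcal M$ then have at most $m+1$ members, and comparing densities gives $m+1\ge m_-$. In either case the condition on runs holds with $\nu=m+2$.

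The terms $\bar e$ and $\mathcal V$ cancel in $I$, so

$$-I=\sum_ke(S^k\tau^{01})+\sum_ke(S^k\tau^{10})\ge0.$$

Since $e\ge0$, no finite modification lowers the energy of any of the four sequences by more than $|I|$. Proposition 3 now gives $I>0$, a contradiction.

Balance implies that $\mathcal D(\mu)$ is a single point $\alpha(\mu)$. Its graph is closed, so $\alpha$ is continuous. By the choice of $\mu_\pm$, its range is $[\alpha_{m_-},\alpha_{m_+}]$.

By the theorem of Morse and Hedlund [16], a minimal balanced subshift of density $\alpha$ contains all the sequences

$$\tau_k=\lfloor\alpha(k+1)+\theta\rfloor-\lfloor\alpha k+\theta\rfloor.\tag{26}$$

For rational $\alpha$ it is a single periodic orbit. Hence the sequences (26) belong to $\mathcal M$.

*Step 3: Gibbs states.* The sequence $s_k=(-1)^{\lfloor\alpha k+\theta\rfloor}$ has the walls (26), so it is $n$-stable for every $n$. Apply Proposition 2(b) to a square $Q$, with $L_n$ exceeding the length of every loop in $Q$.

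For large $H$, the restriction to allowed loops does not affect the layers $|k|\le H/2$. There the measure has the Gibbs conditional probabilities of (1). Let $H\to\infty$ and then $Q\uparrow\mathbb Z^2$ along subsequences, and average over horizontal translations. The limit is a Gibbs state satisfying (24).

*Step 4: locking.* Let $a/p$ be a rational number in $(\alpha_{m_-},\alpha_{m_+})$. Put

$$\mu''=\inf\{\mu:\alpha(\mu)>a/p\},\qquad\mu'=\sup\{\mu\le\mu'':\alpha(\mu)<a/p\}.$$

Then $\alpha=a/p$ on $[\mu',\mu'']$. Suppose that $\mu'=\mu''$.

Take parameters tending to $\mu'$ with $\alpha<a/p$. For each, choose a sequence (26) with $a-1$ walls in the positions $1,\dots,p$. A limit point $\tau^-$ has at most $a$ walls in any $p$ consecutive positions, and at least $ja-1$ in any $jp$ consecutive positions. So all but finitely many windows of length $p$ contain exactly $a$ walls.

Both tails of $\tau^-$ are thus periodic and balanced with density $a/p$. They follow the periodic orbit in $\mathcal M(\mu')$, and replacing a finite word turns $\tau^-$ into a point of that orbit.

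The inequality $U(\tau')-U(\tau)-\ell\bar e\ge0$ passes to the limit. For this replacement its left side equals $-\sum_ke(S^k\tau^-)$. Therefore $\tau^-\in\mathcal M(\mu')$.

Approaching from $\alpha>a/p$, we find in the same way a sequence of $\mathcal M(\mu')$ with $a+1$ walls in $p$ consecutive positions. This contradicts balance, so $\mu'<\mu''$. ∎

For irrational $\alpha$, Eq. (24) shows that the signs of the layer magnetizations are quasiperiodic and not periodic. It also gives, uniformly in $k_0$,

$$\liminf_{N\to\infty}\Big|\frac1N\sum_{k=k_0+1}^{k_0+N}\langle\sigma_{r,k}\rangle e^{-i\pi\alpha k}\Big|\ge\frac2\pi-Cz.$$

Averaging over vertical translations therefore yields a translation-invariant Gibbs state whose structure factor has a Bragg peak at $\pi\alpha$. The incommensurate states are thus bulk equilibrium phases.

For $J_1=J_0$, the case treated in [7], the staircase covers the structures $\langle2^m3\rangle$ with

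$$e^{(3+2\kappa)J_0/T}\le m\le e^{(4-2\kappa)J_0/T},$$

together with all wave numbers between them. These periods diverge as $T\to0$, so the theorem does not conflict with the Fisher–Selke sequence at any fixed order. It confirms the mixed phases of [4] in this range and shows that the branching continues to all orders at a fixed temperature.

For $J_1>4J_0$ we may take $\kappa<(\lambda-4)/2$, which gives $m_-=0$. Every wave number in $[\pi/3,\pi/2)$ then occurs at all sufficiently low temperatures, including all those between $\langle3\rangle$ and $\langle23\rangle$. The ratio 4 comes from the last term of (21), which is negligible even for short runs when $x\ll z$.

The theorem has limits. It does not exclude further Gibbs states at the same couplings. We have not proved that $\alpha(\mu)$ is monotone, nor that the plateaus fill the interval up to a set of measure zero. The temperature $T_0$ is not estimated. Nothing is proved near the transition to the disordered phase, which is also studied in [7].

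In summary, an exact layer-to-layer recursion fixes the sign of the wall interactions in the 3D ANNNI model at all distances, for the wall densities considered here. It follows that, for every ratio $J_1/J_0$, incommensurate order and commensurate phases of unbounded period extend down to arbitrarily low positive temperatures.
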